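\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,a4wide}

\newtheorem{thm}{Theorem}[section]
\newtheorem{crl}[thm]{Corollary}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\pd}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\mB}{\mathcal{B}}
\newcommand{\mD}{\mathcal{D}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\sr}{\mathsf{r}}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title[Soliton resolution for the KdV equation]{Soliton resolution for the KdV equation in $H^s(\R)$, $s\ge-1$}
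\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove soliton resolution for the KdV equation for every real initial datum in $H^s(\R)$, $s\ge-1$. As $t\to\infty$, the solution is the sum of solitons, possibly infinitely many, a linear wave with a slowly varying phase correction, and an error which tends to zero in $H^s$ on the whole line. No smallness, decay or spectral condition is imposed.
\par
This extends the asymptotic stability theorems of Merle--Vega, Mizumachi--Tzvetkov and Buckmaster--Koch, which treat small perturbations of one soliton in the region $x\ge\sigma t$. The proof combines an exact trace formula with a rescaling of the scattering problem at almost every point of the continuous spectrum.
\end{abstract}
\maketitle

\section{Introduction}
This article is concerned with the large time behavior of real solutions of the KdV equation
\begin{equation}\label{eq:KdV}
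\pd_tu+\pd_x^3u+3\pd_x(u^2)=0\,,\qquad u(0)=u_0\,,
\end{equation}
on the line. Its solitons are the translates of $\varphi_c(x-ct)$, where
$$\varphi_c(x)=\frac c2\sech^2\Bigl(\frac{\sqrt c}2x\Bigr)\,,\qquad c>0\,.$$
Killip and Vi\c{s}an (\cite{KV1}) proved that the flow on Schwartz functions extends to a continuous map $\R\times H^{-1}\to H^{-1}$, and by a solution we mean an orbit of this flow. The equation is ill-posed in $H^s$ for $s<-1$ (\cite{Mo}).

Orbital stability of $\varphi_c$ in $H^1$ is due to Benjamin (\cite{Be}) and Bona (\cite{Bo}). Asymptotic stability was proved by Pego and Weinstein (\cite{PW}) in weighted spaces and by Martel and Merle (\cite{MM1,MM2}) in $H^1$. Merle and Vega (\cite{MV}) reached $L^2$, and Mizumachi and Tzvetkov (\cite{MT}) gave another proof which avoids integrability. The asymptotic part of \cite[Theorem~1.1]{MT} says that if $0<\sigma<c_0$ and $\|u_0-\varphi_{c_0}\|_{L^2}$ is small, then
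\begin{equation}\label{eq:MT}
\|u(t)-\varphi_{c_+}(\cdot-x(t))\|_{L^2(x\ge\sigma t)}\to0\,,\qquad \dot x(t)\to c_+
\end{equation}
for some $c_+$ and $x(t)$. Buckmaster and Koch (\cite{BK}) obtained such a convergence in $H^s(x\ge\sigma t)$, for integers $s\ge-1$ and perturbations small in $H^{-1}$. Multisolitons are stable and asymptotically stable in $H^1$ (\cite{MMT}) and $L^2$ (\cite{AMV}), and orbitally stable in $H^{-1}$ (\cite{KV2}). These results are perturbative, and they do not describe the radiation.

For rapidly decreasing data of any size, inverse scattering shows that the solution splits into solitons and radiation (see \cite{ES,GT}). For data which merely belong to $H^s$, the Lax operator may have infinitely many negative eigenvalues, embedded eigenvalues and singular continuous spectrum, and the classical theory does not apply; see the discussion in \cite{KV2}.

There has been recent progress for other equations. For the Benjamin--Ono equation, see \cite{GGM} for soliton resolution with decaying data and \cite{BKV} for coherent structures in $L^2$. For the defocusing cubic NLS, which has no solitons, Chen (\cite{Ch}) showed that modified scattering to a fixed profile can fail in $L^2$ and proved a generalized form of modified scattering. This is the closest result we know to the radiative part of our theorem. Our proof does not use it.

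Let $u_0\in H^{-1}(\R)$. Let $-\kappa_1^2<-\kappa_2^2<\cdots$ be the negative eigenvalues of $-\pd_x^2-u_0$, let $N\in\{0,1,\dots,\infty\}$ be their number, and put $c_j=4\kappa_j^2$. As in \cite{Ry,KVZ,KV2}, we use the regularized determinant
$$a(k)=\det{}_2\bigl(1-\sqrt{R_0}\,u_0\sqrt{R_0}\bigr)\,,\qquad R_0=(-\pd_x^2-k^2)^{-1}\,,\quad \Im k>0\,.$$
We shall see that $\nu(k):=\pi^{-1}\log|a(k+i0)|$ exists and is nonnegative for a.e.\ $k>0$. For Schwartz data, $e^{-\pi\nu}$ is the modulus of the transmission coefficient. Define $u_+$ by
$$\hat u_+(\xi)=|\xi|\,\nu(|\xi|/2)^{1/2}\,,$$
and fix any real $\eta\in C_c^\infty(\R)$ with $\int\eta=1$.

\begin{thm}\label{thm:1}
Let $s\ge-1$ and let $u$ be the solution of \eqref{eq:KdV} with $u_0\in H^s(\R)$. Then $u_+\in H^s(\R)$, and there exist smooth functions $x_j(t)$ and a real function $\Theta(t,\xi)$, smooth and odd in $\xi$, such that
\begin{equation}\label{eq:res}
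\lim_{J\to N}\limsup_{t\to\infty}\Bigl\|u(t)-\sum_{j=1}^J\varphi_{c_j}(\cdot-x_j(t))-e^{i\Theta(t,D)}e^{-t\pd_x^3}u_+\Bigr\|_{H^s(\R)}=0\,,
\end{equation}
where $J\to N$ means $J=N$ if $N$ is finite. Moreover, as $t\to\infty$,
\begin{gather}
\label{eq:xj}
\dot x_j(t)\to c_j\,,\qquad x_j(t)=c_jt+\frac2{c_j}\int_0^{c_jt}(\eta*u_0)\,dx+O(t^{1/3})=c_jt+o(t^{1/2})\,,\\
\label{eq:Theta}
\sup_{\xi\in\R}|\pd_\xi^m\Theta(t,\xi)|=o(t^{m/2})\quad\text{for every $m\ge1$.}
\end{gather}
\end{thm}

Thus every soliton and every wave packet is displaced by $o(t^{1/2})$ from its free position. In physical space this gives the following.

\begin{crl}\label{cor:1}
Let $u_0\in L^2(\R)$. Then for every $\sigma>0$, as $t\to\infty$,
\begin{gather}
\label{eq:right}
\Bigl\|u(t)-\sum_{c_j\ge\sigma}\varphi_{c_j}(\cdot-x_j(t))\Bigr\|_{L^2(x\ge\sigma t)}\to0\,,\\
\label{eq:left}
\Bigl\|u(t,x)-\Bigl(\frac{4k\nu(k)}{3t}\Bigr)^{1/2}\cos\Bigl(\Theta(t,2k)+\frac\pi4-16k^3t\Bigr)\Bigr\|_{L^2(x<0)}\to0\,,
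\end{gather}
where $k=\sqrt{-x/(12t)}$. If $u_0\in H^s(\R)$ with $s>1/2$, then
$$\lim_{J\to N}\limsup_{t\to\infty}\Bigl\|u(t)-\sum_{j=1}^J\varphi_{c_j}(\cdot-x_j(t))\Bigr\|_{L^\infty(\R)}=0\,.$$
\end{crl}

\begin{rem}
If $u_0$ is close to $\varphi_{c_0}$ and $\sigma<c_0$, then \eqref{eq:right} is \eqref{eq:MT} with $c_+=4\kappa_1^2$. Formula \eqref{eq:left} is an $L^2$ version of the Zakharov--Manakov asymptotics (\cite{ZM,GT}).
\end{rem}
\begin{rem}
The exponent $1/2$ in \eqref{eq:xj} is optimal. For $u_0=\varphi_{c_0}+\delta(1+x^2)^{-\alpha/2}$ with $\delta>0$ and $1/2<\alpha<2/3$, the shift $x_1(t)-c_1t$ is of exact order $t^{1-\alpha}$. An unbounded shift was found earlier in \cite{MM2}. The phase $\Theta$ is needed even for Schwartz data, where it contains a multiple of $\nu\log t$. We obtain neither a formula for $\Theta$ nor a rate in \eqref{eq:res}.
\end{rem}

Let us outline the proof. As in \cite{AMV}, we pass to the Gardner variable $w$, whose $L^2$-norm is conserved. We prove a trace formula for this norm, with equality, for all small $w\in L^2$. It is a version of the formulas of \cite{ZF}, and the idea of removing singular terms by cutting the potential comes from Killip and Simon (\cite{KS}). The splitting of the scattering data into two half-lines is modeled on \cite{TT}.

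We then rescale the scattering problem near $x=-12k^2t$. Rescaling Weyl functions at a point of the spectrum is familiar from universality problems (\cite{ELS}). For a.e.\ $k$, the limit is the parabolic cylinder model of Its (\cite{Its}) and Deift and Zhou (\cite{DZ}). This bounds the $L^2$-norm on $x<0$ from below, and the eigenvalues give a lower bound on $x>0$. By the trace formula the two bounds exhaust the conserved norm, so that all weak limits are strong.

We close this section with some notation. The Fourier transform is unitary and $D=-i\pd_x$. We write $\C_+$ for the upper half plane and $\Omega$ for the open first quadrant, so that $z=k^2$ maps $\Omega$ onto $\C_+$. A Herglotz function is an analytic map of $\C_+$ into itself. Boundary values are nontangential. The space $\bH^2$ consists of the analytic functions $F$ on $\C_+$ such that $|F|^2$ has a harmonic majorant; it is the Hardy space of the disc transplanted to $\C_+$. Vectors in $\C^2$ are columns, and $(V_1,V_2)^\sharp=(\bar V_2,\bar V_1)$. We write $A\lesssim B$ for $A\le CB$.

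\section{Scattering data of rough potentials}\label{sec:scat}
This section constructs the scattering data and proves the trace formula. Let
$$M(w)=w'-2w+w^2$$
be the Gardner map. Since $L^1\subset H^{-1}$ and $\pd_x-2:L^2\to H^{-1}$ is invertible, there is a small closed ball $\mB$ about $0$ in real $L^2(\R)$ such that $M$ is bi-Lipschitz from $\mB$ onto a neighborhood of $0$ in $H^{-1}$, and $L[w]:=-\pd_x^2+M(w)\ge-1/4$ on $\mB$. Theorem~\ref{thm:1} is invariant under $u\mapsto\lambda^2u(\lambda^3t,\lambda x)$. Taking $\lambda$ small, we assume from now on that $u_0=-M(w_0)$ with $w_0\in\mB$.

For $w\in\mB$, let $a=a[w]$, $\kappa_j$ and $\nu$ be the objects attached to $u=-M(w)$. We use the following facts from \cite[Sections~1 and 2]{KV2}. The function $a$ is analytic in $\C_+$, its zeros are the $i\kappa_j$, and it is conserved by \eqref{eq:KdV}. Locally uniformly in $k$, it is bounded and continuous in $w\in\mB$. For $k=i\varkappa$ with $\varkappa$ large,
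\begin{equation}\label{eq:series}
-\log a(i\varkappa)=\sum_{\ell\ge2}\frac1\ell\tr\bigl(\sqrt{R_0}\,u\sqrt{R_0}\bigr)^\ell\,,\qquad
\bigl\|\sqrt{R_0}\,u\sqrt{R_0}\bigr\|_{HS}^2=\frac1\varkappa\int\frac{|\hat u(\xi)|^2}{\xi^2+4\varkappa^2}\,d\xi\,.
\end{equation}
This fixes a branch of $\log a$ on $\C_+\setminus i(0,1/2]$. For Schwartz $w$, and by density for $w\in\mB\cap L^1$, the reciprocal of the transmission coefficient is
\begin{equation}\label{eq:JP}
\tilde a(k)=a(k)\exp\Bigl(\frac i{2k}\int(w^2-2w)\,dx\Bigr)\,.
\end{equation}

With the quasi-derivative $\psi^{[1]}=\psi'-w\psi$, the equation $L[w]\psi=k^2\psi$ becomes a system which is linear in $w$:
\begin{equation}\label{eq:sys0}
\psi'=w\psi+\psi^{[1]}\,,\qquad(\psi^{[1]})'=-(2w+k^2)\psi-w\psi^{[1]}\,.
\end{equation}
If $\psi=A+B$ and $\psi^{[1]}=ik(A-B)$, then $\Psi=(A,B)$ satisfies
\begin{equation}\label{eq:sys}
\Psi'=\begin{pmatrix}i(k+w/k)&(1+i/k)w\\(1-i/k)w&-i(k+w/k)\end{pmatrix}\Psi\,.
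\end{equation}
For real $k$, the quantity $|A|^2-|B|^2$ is constant and $\Psi^\sharp$ is also a solution.

We use standard Weyl theory for \eqref{eq:sys0} (see \cite{EGNT}). For $k\in\Omega$ there are solutions $\psi_\pm$, unique up to a factor, which are square integrable near $\pm\infty$. The functions $m_\pm(x,k)=\pm\psi_\pm^{[1]}(x)/\psi_\pm(x)$ are Herglotz in $z=k^2$ and continuous in $w$. The negative eigenvalues are simple. They depend continuously on $w$, and so do their normalized eigenfunctions in $H^1$, up to sign. Put
$$a_\pm=a\bigl[w\one_{\pm(\cdot-x)>0}\bigr]\,,\quad r_\pm=\frac{ik-m_\pm}{ik+m_\pm}\,,\quad
Y_+=a_+\begin{pmatrix}1\\r_+\end{pmatrix}\,,\quad Y_-=a_-\begin{pmatrix}r_-\\1\end{pmatrix}\,.$$
For $m\in\C_+$ we have $|ik-m|\le|i\bar k+m|\le|ik+m|+2\Im k$ and $|ik+m|\ge\Re k$. Hence
\begin{equation}\label{eq:r}
|r_\pm(x,k)|\le1+2\Im k/\Re k\quad\text{for $k\in\Omega$.}
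\end{equation}
If $w\in\mB\cap L^1$, then \eqref{eq:JP} for the truncated potentials shows that the Jost solutions, normalized by $\psi_\pm\sim e^{\pm ikx}$ at $\pm\infty$, are
\begin{equation}\label{eq:Jost}
\Psi_\pm=e^{\pm ikx+iQ_\pm/(2k)}Y_\pm\,,\qquad Q_\pm(x)=\int_{\pm(y-x)>0}(w^2-2w)\,dy\,.
\end{equation}
Since $\det(\Psi_+,\Psi_-)=\tilde a$, we obtain by continuity, for every $w\in\mB$,
\begin{equation}\label{eq:glue}
a=\det(Y_+,Y_-)=a_+a_-(1-r_+r_-)\,,\qquad1-r_+r_-=\frac{2ik(m_++m_-)}{(ik+m_+)(ik+m_-)}\,.
\end{equation}

\begin{prp}[Trace formula]\label{prp:trace}
Let $w\in\mB$. Then $\nu\ge0$ exists a.e., and
\begin{equation}\label{eq:H}
\mH(z):=ik\log a(k)=\int\frac{d\mu(\lambda)}{\lambda-z}\,,\qquad
d\mu=\begin{cases}\sqrt\lambda\,\nu(\sqrt\lambda)\,d\lambda&\text{on $\lambda>0$,}\\
\sqrt{|\lambda|}\,\#\{j:-\kappa_j^2<\lambda\}\,d\lambda&\text{on $\lambda\le0$.}\end{cases}
\end{equation}
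In particular the zeros of $a$ are simple. Furthermore,
\begin{equation}\label{eq:trace}
\|w\|_{L^2}^2=2\int\frac{d\mu(\lambda)}{1+\lambda}=\sum_jG(\kappa_j)+\int_0^\infty\rho(k)\,dk\,,
\end{equation}
where
$$G(\kappa)=\int_0^\kappa\frac{4\tau^2}{1-\tau^2}\,d\tau\,,\qquad\rho(k)=\frac{4k^2\nu(k)}{1+k^2}\,.$$
\end{prp}
\begin{proof}
For Schwartz $w$ we have the classical formula (\cite{DT})
$$\log\tilde a(k)=\sum_j\log\frac{k-i\kappa_j}{k+i\kappa_j}-i\int_\R\frac{\nu(|\tau|)}{\tau-k}\,d\tau\,.$$
By \eqref{eq:series} and \eqref{eq:JP}, $\log a$ is obtained by removing the term of order $1/k$ at infinity. This gives \eqref{eq:H}. The Jost solution at $k=i$ is $\psi_+=\exp(-x-\int_x^\infty w)$. Thus $\tilde a(i)=\exp(-\int w)$ and $2\mH(-1)=\|w\|_{L^2}^2$.

Now approximate $w\in\mB$ by Schwartz functions. In the limit, $2\mH(-1)=\|w\|_{L^2}^2$ and $\mH(z)=c+\int(\lambda-z)^{-1}d\mu$, with a positive measure $\mu$ on $[-1/4,\infty)$ such that $\int(1+\lambda)^{-1}d\mu<\infty$. By \eqref{eq:series}, $c=\lim_{\varkappa\to\infty}\mH(-\varkappa^2)=0$. The continuity of the eigenvalues identifies $\mu$ on $\lambda<0$, and Fatou's theorem identifies its absolutely continuous part on $\lambda>0$. It remains to show that the singular part $\mu_{\rm sing}$, including a possible atom at $0$, vanishes.

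By \eqref{eq:glue}, $1-r_+r_-$ is a quotient of products of Herglotz functions. Its logarithm has bounded imaginary part, so it belongs to $\bH^2$. Hence $ik\log(1-r_+r_-)$ is bounded in $L^2_{loc}$ on the lines $\Im z=\tau$, $0<\tau<1$. By Stieltjes inversion, $\mu_{\rm sing}$ is the sum of the singular parts for $w\one_{(-\infty,x)}$ and $w\one_{(x,\infty)}$.

If $w$ has compact support, then $k\tilde a(k)$ is entire and $|\tilde a|\ge1$ on $\R$. In that case $\mH$ is locally bounded near $[0,\infty)$ and $\mu_{\rm sing}=0$. Cutting a general $w$ at $\pm X$, we conclude that
$$2\int\frac{d\mu_{\rm sing}}{1+\lambda}\le\int_{|x|>X}w^2\,dx\to0\quad\text{as $X\to\infty$.}$$
\end{proof}

By \eqref{eq:r} and \eqref{eq:H}, $Y_\pm$ have boundary values for a.e.\ $k>0$. To pass to limits on the boundary we use an elementary fact.
\begin{itemize}
\item[(W)] Let $F_n\to F$ be a locally uniformly convergent sequence of analytic functions on a rectangle $I+i(0,1)$, with $\sup_{n,\tau}\|F_n(\cdot+i\tau)\|_{L^2(I)}<\infty$. Then the boundary values converge weakly in $L^2(I)$.
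\end{itemize}
Indeed, for $\chi\in C_c^\infty(I)$ the Cauchy--Riemann equations show that $\int F_n(\xi+i\tau)\chi(\xi)\,d\xi$ is Lipschitz in $\tau$, uniformly in $n$.

\begin{lmm}\label{lem:bv}
Fix $x$. On compact intervals $K\subset(0,\infty)$, the boundary values of $Y_\pm$ are continuous in measure as functions of $w\in\mB$. They satisfy
\begin{equation}\label{eq:unit}
|a_\pm|^2(1-|r_\pm|^2)=1\quad\text{for a.e.\ $k>0$.}
\end{equation}
\end{lmm}
\begin{proof}
We treat $Y_+$; the argument for $Y_-$ is the same. Proposition~\ref{prp:trace} and the weak type inequality for the Cauchy transform give
\begin{equation}\label{eq:weak}
\bigl|\{k\in K:|\log a[w](k)|>\lambda\}\bigr|\le C_K\lambda^{-1}\|w\|_{L^2}^2\,.
\end{equation}
For Schwartz $w$, \eqref{eq:unit} follows from \eqref{eq:Jost}. Therefore
$$\int_K|r_+(X,k)|^2\,dk\le2\int_K\log|a_+(X,k)|\,dk\le C_K\|w\|_{L^2(X,\infty)}^2\,.$$
The resulting bound on $r_+$ extends to $\mB$ by \eqref{eq:r} and (W). Hence $Y_+(X)\to(1,0)$ in measure as $X\to\infty$, uniformly for $w$ in compact subsets of $\mB$.

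By \eqref{eq:Jost} and continuity, $Y_+(x)=TY_+(X)$ in $\Omega$. Here $T$ is the transfer matrix of \eqref{eq:sys} from $X$ to $x$, multiplied by $\exp\bigl(ik(X-x)-\frac i{2k}\int_x^X(w^2-2w)\bigr)$. It is analytic in $k\ne0$ and continuous in $w$. For real $k$ it preserves $|A|^2-|B|^2$, so that
$$\|T\|\le2|T_{11}|=2\bigl|a[w\one_{(x,X)}]\bigr|\,.$$
By \eqref{eq:weak} this is bounded in measure, uniformly in $X$ and $w$. Thus the first column of $T$ converges to $Y_+(x)$ in measure, uniformly on compact subsets of $\mB$. Both assertions follow.
\end{proof}

The next lemma provides the compactness needed in Section~\ref{sec:rad}.
\begin{lmm}\label{lem:maj}
The function $\Gamma=(m_+m_--1)/(m_++m_-)$ is Herglotz in $z$. If $K$ is a compact subset of $\{\Re k>0\}$, then for all $w\in\mB$, $x\in\R$ and $k\in K\cap\Omega$,
$$|Y_\pm/a|^2\le C_K(1+\Im\Gamma)\,.$$
\end{lmm}
\begin{proof}
We have
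$$\Im\Gamma=\frac{(1+|m_+|^2)\Im m_-+(1+|m_-|^2)\Im m_+}{|m_++m_-|^2}\,.$$
By \eqref{eq:glue} and \eqref{eq:unit}, for a.e.\ $k>0$,
$$\Bigl|\frac{a_\pm}a\Bigr|^2=\frac{|ik+m_\pm|^2\Im m_\mp}{k|m_++m_-|^2}\le\frac{1+k^2}k\Im\Gamma\,.$$
Choose a compact interval $I\subset(0,\infty)$ such that $\{k^2:k\in K\}$ has positive distance from $\R\setminus I$. By Proposition~\ref{prp:trace}, uniformly in $w$ and $k\in K\cap\Omega$,
$$\frac{\mH(z)}k=\int_I\frac{\nu(\sqrt\lambda)}{\lambda-z}\,d\lambda+O(1)\,.$$
Taking imaginary parts gives $\log|a(k)|=P_z[\one_I\log|a|]+O(1)$, where $P_z$ is the Poisson integral in $\lambda$. The same holds for $a_\pm$. By Jensen's inequality,
$$|a_\pm(k)/a(k)|^2\lesssim1+P_z\bigl[\one_I|a_\pm/a|^2\bigr]\lesssim1+P_z[\Im\Gamma]\le1+\Im\Gamma(z)\,.$$
We conclude by \eqref{eq:r}.
\end{proof}

\section{Time evolution of the scattering data}\label{sec:time}
In this section we let the potential evolve. The estimate below is Kato's local smoothing (\cite{Ka}).
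\begin{lmm}\label{lem:w}
We have $u(t)=-M(w(t))$ with $w\in C(\R;\mB)$ and $\|w(t)\|_{L^2}=\|w_0\|_{L^2}$. Moreover,
\begin{gather}
\label{eq:Gardner}\pd_tw=\pd_x(-\pd_x^2w-6w^2+2w^3)\quad\text{in distributions,}\\
\label{eq:L4}\int_{t_0}^{t_0+T}\int_{|x-x_0|\le T}w^4\,dxdt\lesssim T\quad\text{for all $t_0$, $x_0$ and $T\ge1$.}
\end{gather}
\end{lmm}
\begin{proof}
Suppose that $w_0$ is Schwartz. As the spectrum is conserved, the Jost solution $\psi_+(t,x,i)$ is positive, and $w=1+\psi_+'/\psi_+$ is a Schwartz function with $M(w)=-u$. The functions $e^{\pm4ik^3t}\psi_\pm$ solve the Lax equation
\begin{equation}\label{eq:Lax}
\pd_t\psi=(4k^2-2u)\psi'+u'\psi\,.
\end{equation}
At $k=i$ this gives \eqref{eq:Gardner}. In particular $\int w$ and $\int w^2$ are conserved. For $\chi=\tanh((x-x_0)/T)$,
$$\frac d{dt}\int\chi w^2\,dx=\int\bigl\{\chi'''w^2+\chi'(8w^3-3(\pd_xw)^2-3w^4)\bigr\}\,dx\le\frac CT-\int\chi'w^4\,dx\,,$$
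and \eqref{eq:L4} follows.

In general, approximate $w_0$ by Schwartz functions in $\mB$. By \cite{KV1} and the bi-Lipschitz property of $M$, the corresponding $w$ converge in $C([-T,T];L^2)$ for every $T$. By \eqref{eq:L4} they also converge in $L^3_{loc}(\R^2)$, so all the statements pass to the limit.
\end{proof}

Let $Y_\pm(t,x,k)$ be the vectors attached to $w(t)$, and let $\psi_j(t,x)$ be a real $L^2$-normalized eigenfunction of $L[w(t)]$ for the eigenvalue $-\kappa_j^2$.
\begin{prp}\label{prp:time}
There exist a measurable function $b(k)$ with $|b|^2=|a|^2-1$ and a real function
\begin{equation}\label{eq:gamma}
\gamma(t,x)=2\int_0^xw_0\,dy+O(t^{1/3})\quad\text{uniformly in $x\in\R$ and $t\ge1$}
\end{equation}
with the following property. Put $\Phi(t,x,k)=2kx+8k^3t+\gamma(t,x)/k$. Then for every $t\ge1$ and $x\in\R$,
\begin{gather}
\label{eq:jump}Y_-=aY_+^\sharp+be^{i\Phi}Y_+\quad\text{for a.e.\ $k>0$,}\\
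\label{eq:eig}\psi_j(t,x)^2\le C_j\exp\bigl(-|\Phi(t,x,i\kappa_j)|\bigr)\,.
\end{gather}
\end{prp}
\begin{proof}
Suppose first that $w_0$ is Schwartz. By \eqref{eq:Lax},
$$\Psi_-=\tilde a\Psi_+^\sharp+\tilde b(k)e^{8ik^3t}\Psi_+\quad(k>0)\,,\qquad\Psi_-=\tilde b_je^{8ik^3t}\Psi_+\quad(k=i\kappa_j)\,,$$
with $\tilde b(k)$ and $\tilde b_j$ independent of $(t,x)$ and $|\tilde a|^2-|\tilde b|^2=1$. Put $\gamma(t,x)=Q_-(0,0)-Q_-(t,x)$. Since $Q_++Q_-$ is constant, \eqref{eq:Jost} gives \eqref{eq:jump}. It also gives $Y_-=b_je^{i\Phi}Y_+$ at $k=i\kappa_j$, with a constant $b_j$.

Let $W=\int_{-\infty}^xw\,dy$. Then $\gamma(t,x)=2W(t,x)-2W(0,0)+O(1)$ and $\pd_tW=-\pd_x^2w-6w^2+2w^3$. Let $W_\ell$ be a mollification of $W$ in $x$ at the scale $\ell=t^{2/3}$. By the Schwarz inequality and \eqref{eq:L4},
$$|W-W_\ell|\lesssim\ell^{1/2}\,,\qquad|W_\ell(t,x)-W_\ell(0,x)|\lesssim t\ell^{-5/2}+t\ell^{-1}\,.$$
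This proves \eqref{eq:gamma}, with a constant independent of $w_0$.

For general $w_0$, take Schwartz approximations and let $\gamma(t,x)$ be a limit point of the corresponding values. By Lemma~\ref{lem:bv}, the functions $Y_\pm$, $a$ and $b=\det(Y_-,Y_+^\sharp)|_{t=x=0}$ converge locally in measure. Hence \eqref{eq:gamma} and \eqref{eq:jump} persist.

It remains to prove \eqref{eq:eig} uniformly along the approximating sequence. By \eqref{eq:Jost}, the functions $f_\pm=a_\pm(1+r_\pm)$ are analytic in $\C_+$ and $f_\pm(-\bar k)=\overline{f_\pm(k)}$. By \eqref{eq:r}, $|f_\pm|\lesssim|\Re k|^{-1}$ near $i\kappa_j$. The submean value inequality for $|f_\pm|^{1/2}$ then bounds $f_\pm(i\kappa_j)$ uniformly. The diagonal Green function is $-(m_++m_-)^{-1}=if_+f_-/(2ka)$. Taking residues at $k=i\kappa_j$, we find
$$\psi_j(t,x)^2=\frac{|f_+f_-|}{|a'(i\kappa_j)|}\le C_j\min\bigl\{|b_je^{i\Phi}|,|b_je^{i\Phi}|^{-1}\bigr\}\,.$$
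The constant is uniform because the limiting zero is simple. Apply this at $t=0$ and at a point where the limiting eigenfunction does not vanish. We see that $|b_j|^{\pm1}$ stay bounded. Since $i\Phi(t,x,i\kappa_j)$ is real, \eqref{eq:eig} follows.
\end{proof}

\section{Rigidity of the model problem}\label{sec:model}
The purpose of this section is to classify the scaling limits of \eqref{eq:jump}. Let $L^2_*=L^2(\R,\frac12e^{-|y|}dy)$. For $p\in L^2_*$ and $\zeta\in\C_+$, consider the Dirac system
\begin{equation}\label{eq:Dirac}
\pd_y\Psi=\begin{pmatrix}i\zeta&p\\\bar p&-i\zeta\end{pmatrix}\Psi\,.
\end{equation}
Its solutions $\Psi=(A,B)$ satisfy
\begin{equation}\label{eq:flux}
\pd_y(|A|^2-|B|^2)=-2\Im\zeta\,|\Psi|^2\,.
\end{equation}
The solutions which are square integrable near $+\infty$, respectively $-\infty$, are the multiples of the solution with value $(1,\sr_+(\zeta))$, respectively $(\sr_-(\zeta),1)$, at $y=0$. Here $|\sr_\pm|<1$. The Weyl functions $\sr_\pm$ determine $p$ on $\pm y>0$; see \cite{Sa} for this uniqueness theorem for locally square integrable potentials. The Riccati equation $\sr'=-2i\zeta\sr+\bar p-p\sr^2$ for $\sr=B/A$ shows that
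\begin{equation}\label{eq:rinf}
|\sr_+(i\tau)|\le2\int_0^\infty e^{-2\tau y}|p(y)|\,dy\to0\quad\text{as $\tau\to\infty$.}
\end{equation}

\begin{lmm}\label{lem:model}
Let $a_0,b_0\in\C$ satisfy $|a_0|^2-|b_0|^2=1$, and write $|a_0|=e^{\pi\nu_0}$. Suppose that there are $\alpha_\pm\in\bH^2$ such that $V_+=\alpha_+(1,\sr_+)$ and $V_-=\alpha_-(\sr_-,1)$ satisfy
\begin{equation}\label{eq:model}
\det(V_+,V_-)=a_0\ \text{ in $\C_+$,}\qquad V_-=a_0V_+^\sharp+b_0e^{i\zeta^2}V_+\ \text{ a.e.\ on $\R$.}
\end{equation}
Then $p(y)=\sqrt{2\nu_0}\,e^{i\theta-iy^2}$ for some $\theta\in\R$.
\end{lmm}
\begin{proof}
Let $\beta=\sqrt{2\nu_0}$ and $\omega=(1-i)\zeta$. With the parabolic cylinder functions $D_n$, put
$$F(\zeta)=e^{\pi\nu_0/4}\begin{pmatrix}D_{-i\nu_0}(\omega)\\-\frac{1+i}2\beta D_{-i\nu_0-1}(\omega)\end{pmatrix}\,,\qquad
\tilde F(\zeta)=\begin{pmatrix}-\overline{F_2(-\bar\zeta)}\\\overline{F_1(-\bar\zeta)}\end{pmatrix}\,.$$
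The relations $D_n'+\frac\omega2D_n=nD_{n-1}$ and $D_{n-1}'-\frac\omega2D_{n-1}=-D_n$ show that $F$ and $\tilde F$ solve
$$\pd_\zeta F=\begin{pmatrix}i\zeta&\beta\\\beta&-i\zeta\end{pmatrix}F\,.$$
By \cite[\S12.9]{DLMF}, as $\omega\to\infty$ with $-\pi/4\le\arg\omega\le3\pi/4$,
$$e^{\omega^2/4}D_n(\omega)=\omega^n\bigl(1+O(\omega^{-2})\bigr)+\one_{\arg\omega\ge\pi/2}\,O\bigl(e^{\omega^2/2}\omega^{-n-1}\bigr)\,.$$
Hence $V_+^*=e^{-i\zeta^2/2}F$ and $V_-^*=e^{i\zeta^2/2}\tilde F$ are bounded in $\C_+$. Wronskians are constant. Letting $\zeta\to+\infty$ we get $\det(F,F^\sharp)=1$ on $\R$, and letting $\zeta\to i\infty$ we get $\det(F,\tilde F)=e^{\pi\nu_0}$. Thus $\tilde F=e^{\pi\nu_0}F^\sharp+b_*F$ on $\R$ for a constant $b_*$. Since $|\tilde F_2|^2-|\tilde F_1|^2=1$, we have $|b_*|=|b_0|$.

It follows that $V_\pm^*$ solve \eqref{eq:model} with the constants $(e^{\pi\nu_0},b_*)$. After multiplying $V_+$ and $V_-$ by unimodular constants, we may assume that $(a_0,b_0)=(e^{\pi\nu_0},b_*)$. The matrix $E=(V_+,V_-)(V_+^*,V_-^*)^{-1}$ has determinant $1$ and entries in $\bH^2$. On $\R$ it equals $(V_+,V_+^\sharp)(V_+^*,V_+^{*\sharp})^{-1}$, so that $E_{22}=\bar E_{11}$ and $E_{12}=\bar E_{21}$ there. Two functions in $\bH^2$ with conjugate boundary values are constant. Thus $E$ is constant.

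The ratio of the second component of $V_+^*$ to the first tends to $0$ at $i\infty$. By \eqref{eq:rinf}, $E_{21}=0$, and so $E=\diag(e^{i\theta/2},e^{-i\theta/2})$ with $\theta\in\R$. Now
$$E\diag(e^{-iy^2/2},e^{iy^2/2})F(\zeta+y)\quad\text{and}\quad E\diag(e^{-iy^2/2},e^{iy^2/2})\tilde F(\zeta+y)$$
solve \eqref{eq:Dirac} with the potential $\beta e^{i\theta-iy^2}$, and they decay exponentially at $+\infty$ and $-\infty$, respectively. At $y=0$ they are proportional to $V_+$ and $V_-$. This potential therefore has the same Weyl functions as $p$, and the two coincide.
\end{proof}

\section{Local behavior of the radiation}\label{sec:rad}
Here we study $w(t)$ in windows of length about $t^{1/2}$ around $x=-12k^2t$. For $k>0$, let $\eps=(24kt)^{-1/2}$ and
\begin{gather*}
w_{t,k}(y)=\eps^{-1}w(t,-12k^2t+y/\eps)\one_{|y|\le t^{1/4}}\,,\qquad\mE(t,k)=\|w_{t,k}\|_{L^2_*}^2\,,\\
\mD(t,k)=\min_{\theta\in\R}\bigl\|w_{t,k}-\sqrt{2\rho(k)}\cos(2ky/\eps-y^2+\theta)\bigr\|_{L^2_*}^2\,.
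\end{gather*}
\begin{prp}\label{prp:local}
For a.e.\ $k>0$ the following holds. We have $\liminf_{t\to\infty}\mE(t,k)\ge\rho(k)$, and $\mD(t_n,k)\to0$ for every sequence $t_n\to\infty$ such that $\mE(t_n,k)\to\rho(k)$.
\end{prp}
\begin{proof}
Let $k_0>0$ be a point where $a$ has a nontangential limit $a_0$ with $|a_0|^2-|b(k_0)|^2=1$, and which is a Lebesgue point of the bounded functions $1/\bar a$ and $b/\bar a$. Almost every point has these properties. Let $t_n\to\infty$ with $\mE(t_n,k_0)$ bounded. We pass to subsequences freely. Put
$$\eps_n=(24k_0t_n)^{-1/2}\,,\quad X_n=-12k_0^2t_n\,,\quad w_n=w_{t_n,k_0}\,,\quad k_n(\zeta)=(k_0^2+2k_0\eps_n\zeta)^{1/2}\,.$$
Then $k_n$ maps $\C_+$ onto $\Omega$, and $(k_n(\zeta)-k_0)/\eps_n\to\zeta$ locally uniformly.

\emph{Step 1: the limiting system.} We may assume that $w_n\rightharpoonup v$ and $e^{-2ik_0y/\eps_n}w_n\rightharpoonup h$ in $L^2_*$. In \eqref{eq:sys}, put $t=t_n$, $k=k_n(\zeta)$ and $x=X_n+y/\eps_n$, and multiply $\Psi$ by $\diag(e^{-ik_0y/\eps_n},e^{ik_0y/\eps_n})$. The coefficient matrix of the resulting system in $y$ converges weakly in $L^2_{loc}$ to
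$$\begin{pmatrix}i(\zeta+v/k_0)&(1+i/k_0)h\\(1-i/k_0)\bar h&-i(\zeta+v/k_0)\end{pmatrix}\,.$$
By Gronwall's inequality and the Arzel\`a--Ascoli theorem, solutions with convergent data at $y=0$ converge locally uniformly. A diagonal unitary gauge transformation, equal to the identity at $y=0$, turns the limit into \eqref{eq:Dirac} with
\begin{equation}\label{eq:p}
p(y)=\Bigl(1+\frac i{k_0}\Bigr)h(y)\exp\Bigl(-\frac{2i}{k_0}\int_0^yv\Bigr)\,.
\end{equation}

Fix $\zeta\in\C_+$ and let $\sr$ be a limit point of $r_+(t_n,X_n,k_n(\zeta))$. Since \eqref{eq:r} holds at every $x$, the solution of \eqref{eq:Dirac} with data $(1,\sr)$ satisfies $|B|\le|A|$ for all $y$. By \eqref{eq:flux} it is square integrable near $+\infty$, so $\sr=\sr_+(\zeta)$. The same argument applies to $r_-$, and we obtain
\begin{equation}\label{eq:rconv}
r_\pm(t_n,X_n,k_n(\zeta))\to\sr_\pm(\zeta)\quad\text{for $\zeta\in\C_+$.}
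\end{equation}

\emph{Step 2: compactness.} Let $Z_\pm^n(\zeta)$ and $\Gamma_n(\zeta)$ be the values of $Y_\pm/a$ and $\Gamma$ at $(t_n,X_n,k_n(\zeta))$. By \eqref{eq:rconv}, the values of $m_\pm$ converge to $ik_0(1-\sr_\pm)/(1+\sr_\pm)\in\C_+$. Hence the Herglotz functions $\Gamma_n$ converge to a Herglotz function $\Gamma_\infty$. Lemma~\ref{lem:maj} gives
$$|Z_\pm^n|^2\le C(1+\Im\Gamma_n)\quad\text{for $|\zeta|\le k_0/(4\eps_n)$.}$$
By Montel's theorem we may assume that $Z_\pm^n\to Z_\pm$ locally uniformly in $\C_+$. Then $|Z_\pm|^2\le C(1+\Im\Gamma_\infty)$, so the components of $Z_\pm$ lie in $\bH^2$. Moreover,
$$\int_\R\frac{\Im\Gamma_n(\xi+i\tau)}{1+\xi^2}\,d\xi\le\pi\Im\Gamma_n(i+i\tau)\lesssim1\quad\text{for $0<\tau<1$.}$$
By (W), the boundary values of $Z_\pm^n$ converge to those of $Z_\pm$ weakly in $L^2_{loc}(\R)$.

\emph{Step 3: the limit of the scattering relation.} Dividing \eqref{eq:jump} by $|a|^2$, we have
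\begin{equation}\label{eq:jumpn}
\frac1{\bar a}Z_-^n=(Z_+^n)^\sharp+\frac b{\bar a}e^{i\Phi}Z_+^n
\end{equation}
a.e.\ on every bounded interval, for large $n$. At $(t,x)=(t_n,X_n)$,
$$\Phi(k)-\Phi(k_0)=24k_0t_n(k-k_0)^2+8t_n(k-k_0)^3+\gamma(t_n,X_n)\Bigl(\frac1k-\frac1{k_0}\Bigr)\,.$$
Since $\int_0^xw_0=o(|x|^{1/2})$, \eqref{eq:gamma} implies $\eps_n\gamma(t_n,X_n)\to0$. Therefore $\Phi(k_n(\zeta))-\Phi(k_0)\to\zeta^2$. We may assume that $b(k_0)e^{i\Phi(k_0)}$ tends to some $b_0$. The coefficients in \eqref{eq:jumpn} are bounded by $1$, and by the choice of $k_0$ they converge in $L^2_{loc}$ to $1/\bar a_0$ and $b_0e^{i\zeta^2}/\bar a_0$. We can thus pass to the limit in \eqref{eq:jumpn}. Also $\det(Z_+,Z_-)=1/a_0$ by \eqref{eq:glue}. In view of \eqref{eq:rconv}, the vectors $V_\pm=a_0Z_\pm$ satisfy the hypotheses of Lemma~\ref{lem:model}.

\emph{Step 4: conclusion.} Lemma~\ref{lem:model} gives $p=\sqrt{2\nu(k_0)}e^{i\theta-iy^2}$. By \eqref{eq:p}, $2|h|^2=\rho(k_0)$ a.e. Let $g_n=2\Re(he^{2ik_0y/\eps_n})$. By the Riemann--Lebesgue lemma and the definition of $h$, both $\|g_n\|_{L^2_*}^2$ and $(w_n,g_n)_{L^2_*}$ tend to $\rho(k_0)$. Hence
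$$\mE(t_n,k_0)=\rho(k_0)+\|w_n-g_n\|_{L^2_*}^2+o(1)\,,$$
which proves the lower bound. If $\mE(t_n,k_0)\to\rho(k_0)$, then $w_n-g_n\to0$. Since $g_n\rightharpoonup0$, we get $v=0$. Now \eqref{eq:p} shows that $h$ is a constant multiple of $e^{-iy^2}$, and so $\mD(t_n,k_0)\to0$.
\end{proof}

\section{Position and shape of the solitons}\label{sec:sol}
We turn to the region $x>0$. Let $y_j(t)$ be the smallest point at which $\psi_j(t,\cdot)^2$ attains its maximum.
\begin{lmm}\label{lem:sol}
For $t\ge1$,
\begin{equation}\label{eq:yj}
y_j(t)=c_jt+\frac4{c_j}\int_0^{c_jt}w_0\,dx+O(t^{1/3})\,.
\end{equation}
If $t_n\to\infty$ and $w(t_n,\cdot+y_j(t_n))\rightharpoonup v$ in $L^2$, then $\|v\|_{L^2}^2\ge G(\kappa_j)$. Equality implies $M(v)=-\varphi_{c_j}$.
\end{lmm}
\begin{proof}
We have
$$\kappa_j^2\|\psi_j\|_{H^1}^2\le\langle u,\psi_j^2\rangle\lesssim\|\psi_j\|_{L^\infty}\|\psi_j\|_{H^1}\lesssim\|\psi_j\|_{H^1}^{3/2}\,.$$
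Thus $\|\psi_j\|_{H^1}$ is bounded above and $\|\psi_j\|_{L^\infty}$ is bounded below, uniformly in $t$. By \eqref{eq:eig}, $\Phi(t,y_j(t),i\kappa_j)$ is bounded. By \eqref{eq:gamma}, this means that
$$y_j=c_jt+\frac4{c_j}\int_0^{y_j}w_0\,dx+O(t^{1/3})\,.$$
The Schwarz inequality gives first $y_j-c_jt=O(t^{1/2})$ and then \eqref{eq:yj}.

By \eqref{eq:sys0}, $\psi_j^{[1]}$ is bounded in $L^2$ and its derivative is bounded in $L^1+L^2$. So it is bounded in $L^\infty$, and then in $H^1$. Along a subsequence, the translates of $(\psi_j,\psi_j^{[1]})$ by $y_j(t_n)$ converge locally uniformly. Since \eqref{eq:sys0} is linear in $w$, the limit is an eigenfunction of $L[v]$ with eigenvalue $-\kappa_j^2$. Its modulus has a positive maximum at $0$.

Now \eqref{eq:trace} gives $\|v\|_{L^2}^2\ge G(\kappa_j)$. In the case of equality, Proposition~\ref{prp:trace} yields
$$a[v](k)=\frac{k-i\kappa_j}{k+i\kappa_j}e^{2i\kappa_j/k}\,.$$
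By \cite[Theorem~1.4]{KV2}, the only $H^{-1}$ potentials with this determinant are the translates of $-\varphi_{c_j}$. The maximum of the eigenfunction fixes the center at $0$.
\end{proof}

\section{The $L^2$-asymptotics of $w$}\label{sec:L2}
In this section the conservation of $\|w\|_{L^2}$ turns the lower bounds into strong convergence. Let $U(t,k)=\sqrt{24kt}\,w(t,-12k^2t)$, so that $\|U(t)\|_{L^2(0,\infty)}=\|w(t)\|_{L^2(x<0)}$. The letter $K$ denotes a compact interval in $(0,\infty)$.
\begin{prp}\label{prp:L2}
There are $S_j\in\mB$ with $M(S_j)=-\varphi_{c_j}$ such that, for every finite $J\le N$,
\begin{equation}\label{eq:wsol}
\lim_{t\to\infty}\Bigl\|w(t)\one_{x>0}-\sum_{j\le J}S_j(\cdot-y_j(t))\Bigr\|_{L^2}^2=\sum_{j>J}G(\kappa_j)\,.
\end{equation}
Moreover, for every $K$,
\begin{equation}\label{eq:wrad}
\limsup_{t\to\infty}\int_{(0,\infty)\setminus K}U^2\,dk\le\int_{(0,\infty)\setminus K}\rho\,dk\,,\qquad\lim_{t\to\infty}\int_K\mD(t,k)\,dk=0\,.
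\end{equation}
\end{prp}
\begin{proof}
For $|y|\le t^{1/4}$, the map $k\mapsto-12k^2t+y\sqrt{24kt}$ has derivative $-24kt(1+O(t^{-1/4}))$ on $K$. Hence for any compact interval $K'$ in the interior of $K$,
\begin{equation}\label{eq:cv}
\int_{K'}\mE(t,k)\,dk\le(1+o(1))\int_KU(t,k)^2\,dk\,.
\end{equation}
Proposition~\ref{prp:local} and Fatou's lemma give $\liminf\int_KU^2\ge\int_K\rho$. In particular $\liminf\int_{x<0}w^2\ge\int_0^\infty\rho$.

Given $t_n\to\infty$, choose a subsequence along which $w(t_n,\cdot+y_j(t_n))\rightharpoonup v_j$ for all $j$. The limits $c_j$ of $y_j(t)/t$ are positive and distinct, so that
$$\liminf_{n\to\infty}\int_{x>0}w(t_n)^2\,dx\ge\sum_j\|v_j\|_{L^2}^2\ge\sum_jG(\kappa_j)\,.$$
By \eqref{eq:trace}, the two lower bounds add up to $\|w(t)\|_{L^2}^2$. Therefore
$$\int_{x<0}w^2\,dx\to\int_0^\infty\rho\,dk\,,\qquad\int_{x>0}w^2\,dx\to\sum_jG(\kappa_j)\,,\qquad\|v_j\|_{L^2}^2=G(\kappa_j)\,.$$
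By Lemma~\ref{lem:sol}, $v_j$ is the unique $S_j\in\mB$ with $M(S_j)=-\varphi_{c_j}$. Expanding the square, we obtain \eqref{eq:wsol}. The first part of \eqref{eq:wrad} also follows.

By dominated convergence, $\int_K(\rho-\mE)_+\to0$. By \eqref{eq:cv}, $\limsup\int_K\mE\le\int_0^\infty\rho$. Thus $\limsup\int_K|\mE-\rho|\le\int_{(0,\infty)\setminus K}\rho$. Enlarging $K$, we see that $\mE(t,\cdot)\to\rho$ in $L^1_{loc}(0,\infty)$. Every sequence of times then has a subsequence along which $\mE\to\rho$ a.e., and hence $\mD\to0$ a.e.\ by Proposition~\ref{prp:local}. Since $\mD\le2\mE+4\rho$, this proves the second part of \eqref{eq:wrad}.
\end{proof}

Next we patch the local phases together.
\begin{lmm}\label{lem:phase}
There are real functions $\vartheta(t,\cdot)\in C_c^\infty(0,\infty)$ such that $\sup_k|\pd_k^m\vartheta|=o(t^{m/2})$ for $m\ge1$ and
$$\bigl\|U(t,k)-\sqrt{2\rho(k)}\cos(\vartheta(t,k)+\pi/4-16k^3t)\bigr\|_{L^2(0,\infty)}\to0\,.$$
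\end{lmm}
\begin{proof}
Fix $K$ and $R\ge9$. For large $t$, divide $K$ into equal intervals $I$ of length between $Rt^{-1/2}$ and $2Rt^{-1/2}$. Let $\theta_I\in[0,2\pi]$ minimize
$$\int_I\bigl|U-\sqrt{2\rho}\cos(\theta+\pi/4-16k^3t)\bigr|^2\,dk\,,$$
and let $\delta_I$ be the minimum. For $k_0,k\in I$, put $\eps=(24k_0t)^{-1/2}$ and $y=12t\eps(k_0^2-k^2)$. With constants depending on $K$ and $R$, we have $|y|\lesssim1$, $|dk/dy|\lesssim|I|$ and
$$U(t,k)=\sqrt{k/k_0}\,w_{t,k_0}(y)\,,\qquad16(k_0^3-k^3)t=2k_0y/\eps-y^2+O(t^{-1/2})\,.$$
It follows that
$$\delta_I\lesssim|I|\bigl(\mD(t,k_0)+t^{-1}\rho(k_0)\bigr)+\int_I\bigl|\sqrt{\rho(k)}-\sqrt{\rho(k_0)}\bigr|^2\,dk\,.$$
Average over $k_0\in I$ and sum over $I$. By \eqref{eq:wrad} and the continuity of translations in $L^2$, we get $\sum_I\delta_I\to0$.

Let $\vartheta=\sum_I\theta_I\chi_I$, where $\chi_I$ is a smooth cutoff supported in $I$ and equal to $1$ except within $(R/t)^{1/2}$ of its endpoints. We can arrange that $|\pd_k^m\vartheta|\le C_m(t/R)^{m/2}$. By \eqref{eq:wrad}, the upper limit of the square of the norm in the lemma is at most an absolute constant times
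$$\int_{(0,\infty)\setminus K}\rho\,dk+\sup_{|E|\le2|K|R^{-1/2}}\int_E\rho\,dk\,.$$
This is arbitrarily small if we take first $K$ and then $R$ large. It remains to let $K\uparrow(0,\infty)$ and $R\to\infty$ along such choices, sufficiently slowly as $t\to\infty$.
\end{proof}

\begin{lmm}\label{lem:sp}
Let $\Theta$ be real and odd in $\xi$ and satisfy \eqref{eq:Theta}. Let $\hat f\in L^2$ be real and even. Then, with $k=\sqrt{-x/(12t)}$,
$$e^{i\Theta(t,D)}e^{-t\pd_x^3}f=\one_{x<0}\frac{\hat f(2k)}{\sqrt{3kt}}\cos\Bigl(\Theta(t,2k)+\frac\pi4-16k^3t\Bigr)+o_{L^2}(1)\,.$$
In particular the left hand side tends to $0$ in $L^2+L^\infty$.
\end{lmm}
\begin{proof}
For $g\in L^2(0,\infty)$ and $\xi_0=\sqrt{-x/(3t)}$, put
$$\mathcal I_tg=\frac1{\sqrt{2\pi}}\int_0^\infty e^{i(x\xi+t\xi^3+\Theta(t,\xi))}g(\xi)\,d\xi\,,\qquad
\mathcal J_tg=\one_{x<0}\frac{e^{i(\Theta(t,\xi_0)+\pi/4-2t\xi_0^3)}}{\sqrt{6t\xi_0}}g(\xi_0)\,.$$
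Both maps are isometries into $L^2(\R)$. It suffices to prove $(\mathcal I_tg,\mathcal J_tg)_{L^2}\to\|g\|_{L^2}^2$ for $g\in C_c^\infty(0,\infty)$. Indeed, then $\mathcal I_t-\mathcal J_t\to0$ strongly, and we take twice the real part with $g=\hat f$.

Let $\xi_0\in\operatorname{supp}g$ and substitute $\xi=\xi_0+t^{-1/2}\tau$. Then $x\xi+t\xi^3=-2t\xi_0^3+3\xi_0\tau^2+t^{-1/2}\tau^3$. On the support of $g$, the first $\tau$-derivative of this phase is comparable to $\tau$ and the higher ones are bounded. By \eqref{eq:Theta}, the $\tau$-derivatives of $e^{i\Theta}g$ tend to $0$ uniformly. After a smooth cutoff, two integrations by parts bound the integral over $|\tau|\ge R$ by $C/R$. On $|\tau|\le2R$ we may freeze $e^{i\Theta}g$ at $\xi_0$ and drop the cubic term. The Fresnel integral then gives $\mathcal I_tg-\mathcal J_tg=o(t^{-1/2})$ uniformly on the support of $\mathcal J_tg$. This support has measure $O(t)$, and the claim follows.

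For the last assertion, split the main term according to whether $k^{-1/2}|\hat f(2k)|\le t^{1/4}$ or not.
\end{proof}

\section{Proof of Theorem~\ref{thm:1} and Corollary~\ref{cor:1}}
\begin{proof}[Proof of Theorem~\ref{thm:1}]
We begin with the trajectories. We claim that
\begin{equation}\label{eq:incr}
\sup_{0\le\tau\le1}|y_j(t+\tau)-y_j(t)-c_j\tau|\to0\quad\text{as $t\to\infty$.}
\end{equation}
By \eqref{eq:yj} and \eqref{eq:wsol},
$$w(t+\tau,x+y_j(t))-S_j(x+y_j(t)-y_j(t+\tau))\to0$$
in $L^2_{loc}(\R)$, uniformly in $\tau\in[0,1]$. The function $S_j$ is bounded, because $S_j'\in L^1+L^2$. By \eqref{eq:L4}, the convergence also holds in $L^3_{loc}([0,1]\times\R)$. By Lemma~\ref{lem:w}, both $w$ and $S_j(x-c_jt)$ solve \eqref{eq:Gardner}. Hence for $\chi\in C_c^\infty(\R)$,
$$\frac d{d\tau}\int w(t+\tau,x+y_j(t)+c_j\tau)\chi(x)\,dx\to0\quad\text{in $L^1(0,1)$.}$$
Therefore $S_j(\cdot+y_j(t)+c_j\tau-y_j(t+\tau))\rightharpoonup S_j$ uniformly in $\tau$, which proves \eqref{eq:incr}.

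Take a real $\chi_0\in C_c^\infty(0,1)$ with integral $1$ and set
$$x_j(t)=\int\bigl(y_j(t+\tau)-c_j\tau\bigr)\chi_0(\tau)\,d\tau\,.$$
By \eqref{eq:incr}, $x_j-y_j\to0$ and $\dot x_j=-\int y_j(t+\tau)\chi_0'(\tau)\,d\tau\to c_j$. Since $u_0=2w_0-w_0'-w_0^2$, we have $\int_0^X\eta*u_0=2\int_0^Xw_0+O(1)=o(X^{1/2})$. Thus \eqref{eq:xj} follows from \eqref{eq:yj}.

Next we prove \eqref{eq:res} for $s=-1$. Let $\Theta_0(t,\xi)$ be the odd extension of $\vartheta(t,\xi/2)$, and put
$$\hat w_+(\xi)=\tfrac12\rho(|\xi|/2)^{1/2}\,,\qquad w_{\rm rad}=e^{i\Theta_0(t,D)}e^{-t\pd_x^3}w_+\,,\qquad w_J=\sum_{j\le J}S_j(\cdot-x_j(t))\,.$$
Lemmas~\ref{lem:phase} and \ref{lem:sp} show that $w\one_{x<0}-w_{\rm rad}\to0$ in $L^2$. Together with \eqref{eq:wsol}, this gives
$$\lim_{J\to N}\limsup_{t\to\infty}\|w-w_J-w_{\rm rad}\|_{L^2}=0\,.$$
The map $M:L^2\to H^{-1}$ is Lipschitz on bounded sets. Products of distinct summands of $w_J$ tend to $0$ in $L^1$. By Lemma~\ref{lem:sp}, $w_{\rm rad}(w_{\rm rad}+2w_J)\to0$ in $L^1+L^2\subset H^{-1}$. Hence
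$$-M(w_J+w_{\rm rad})=\sum_{j\le J}\varphi_{c_j}(\cdot-x_j(t))+(2-\pd_x)w_{\rm rad}+o_{H^{-1}}(1)\,.$$
Since $|2-i\xi|\hat w_+=\hat u_+$, we obtain \eqref{eq:res} for $s=-1$ with $\Theta=\Theta_0-\arctan(\xi/2)$. This phase satisfies \eqref{eq:Theta}.

Finally let $s>-1$, and let $P_\Lambda$ be the projection onto $|\xi|\le\Lambda$. By the case $s=-1$, \eqref{eq:res} holds in $H^s$ after applying $P_\Lambda$. The solitons are asymptotically orthogonal, and
$$\sum_j\|\varphi_{c_j}\|_{H^s}^2\lesssim\sum_j\kappa_j^3\lesssim\sum_jG(\kappa_j)<\infty\,.$$
By Lemma~\ref{lem:equi} below, $u(t)$ is bounded in $H^s$. Hence $\|P_\Lambda u_+\|_{H^s}$ is bounded independently of $\Lambda$, and $u_+\in H^s$. The upper limit as $t\to\infty$ of the norm of the high frequency part in \eqref{eq:res} is at most
$$\sup_t\|(1-P_\Lambda)u(t)\|_{H^s}+\Bigl(\sum_j\|(1-P_\Lambda)\varphi_{c_j}\|_{H^s}^2\Bigr)^{1/2}+\|(1-P_\Lambda)u_+\|_{H^s}\,.$$
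By Lemma~\ref{lem:equi} this tends to $0$ as $\Lambda\to\infty$, and the theorem is proved.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:1}]
Formulas \eqref{eq:right} and \eqref{eq:left} follow from \eqref{eq:res} with $s=0$, from \eqref{eq:xj}, and from Lemma~\ref{lem:sp} with $f=u_+$. If $s>1/2$, split the radiation by a smooth frequency cutoff. The low frequency part tends to $0$ in $L^\infty$ by the last assertion of Lemma~\ref{lem:sp}. The high frequency part is uniformly small in $H^s\subset L^\infty$.
\end{proof}

\section{Appendix: Equicontinuity of orbits in $H^s$}
For low regularities the following lemma is known; see \cite{KVZ,KV1,KV2}. We adapt the method of these papers to all $s>-1$.
\begin{lmm}\label{lem:equi}
If $s>-1$ and $u_0\in H^s$, then $\sup_t\|u(t)\|_{H^s}<\infty$, and $\sup_t\|(1-P_\Lambda)u(t)\|_{H^s}\to0$ as $\Lambda\to\infty$.
\end{lmm}
\begin{proof}
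The uniform bound follows from the conserved $H^s$ energies for KdV of Koch and Tataru (\cite{KT}). Let $\tau=(2\varkappa)^{-2}$. According to \eqref{eq:series}, write the conserved quantity $-8\varkappa^3\log a(i\varkappa)$ as $\sum_{\ell\ge2}F_\ell(\tau)$. Then $F_2=\int(1+\tau\xi^2)^{-1}|\hat u|^2d\xi$. Fix an integer $n\ge3|s|+1$ and put
$$\Delta F(\tau)=\sum_{j=0}^n(-1)^j\binom njF((j+1)\tau)\,.$$
This operator annihilates polynomials of degree less than $n$, and
$$\Delta\frac1{1+\tau\xi^2}=\frac{n!\,(\tau\xi^2)^n}{\prod_{j=1}^{n+1}(1+j\tau\xi^2)}\,.$$
We claim that for large $\varkappa$, uniformly in $t$,
\begin{equation}\label{eq:high}
\sum_{\ell\ge3}|\Delta F_\ell(\tau)|\lesssim\varkappa^{-2s-1/2}\,.
\end{equation}
By \eqref{eq:series}, $|F_\ell|\le\varkappa^3(C\varkappa^{-3/2-\min(s,0)})^\ell$. This proves \eqref{eq:high} if $s\le1/2$. If $s>1/2$, it handles the terms with $\ell\ge2s+3$. For the remaining terms we compute the trace in Fourier variables:
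\begin{gather*}
F_\ell(\tau)=\int_{\xi_1+\dots+\xi_\ell=0}\tau^{\ell-2}g_\ell(\sqrt\tau\,\xi)\prod_{i=1}^\ell\hat u(\xi_i)\,,\\
g_\ell(\xi)=C_\ell\int_\R\prod_{i=1}^\ell\Bigl(\frac14+(y+\xi_1+\dots+\xi_i)^2\Bigr)^{-1}dy\,.
\end{gather*}
The function $g_\ell$ is smooth, bounded and even. Since $n-\ell+2>s$, Taylor's formula gives
$$\bigl|\Delta\bigl(\tau^{\ell-2}g_\ell(\sqrt\tau\,\xi)\bigr)\bigr|\lesssim\tau^{\ell-2}\min\{1,\tau|\xi|^2\}^{n-\ell+2}\le\tau^{1+s}|\xi|^{2s}\,.$$
The two largest $|\xi_i|$ are comparable. Hence $|\Delta F_\ell|\lesssim\tau^{1+s}\|u\|_{H^s}^2\|\hat u\|_{L^1}^{\ell-2}$, and \eqref{eq:high} follows.

Let $\omega_\Lambda(\xi)=\int_\Lambda^\infty\varkappa^{2s-1}\Delta(1+\tau\xi^2)^{-1}\,d\varkappa$ for large $\Lambda$. Since $-1<s<n$, we have $0\le\omega_\Lambda\lesssim(1+\xi^2)^s$, and $\omega_\Lambda\gtrsim(1+\xi^2)^s$ for $|\xi|\ge\Lambda$. The conservation law and \eqref{eq:high} yield
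$$\int\omega_\Lambda|\hat u(t)|^2\,d\xi\le\int\omega_\Lambda|\hat u_0|^2\,d\xi+C\Lambda^{-1/2}\,.$$
The right hand side tends to $0$ by dominated convergence.
\end{proof}

\end{document}
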